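\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\inn}{\mathit{in}}
\newcommand{\out}{\mathit{out}}

\title{Deciding Conjugacy of Rational, Regular\\ and Polyregular Transductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A relation on words is conjugate if the two words in each of its pairs are cyclic shifts of one another. Aiswarya, Manuel and Sunny decided this property for rational relations in exponential time. They left open its exact complexity and its extension to regular and polyregular functions. We settle all three questions.
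\begin{enumerate}
\item For rational relations the problem is $\mathsf{NL}$-complete on transducers and $\mathsf{NC}^1$-complete on rational expressions.
\item For regular functions, given by two-way transducers, it is $\mathsf{PSPACE}$-complete.
\item For polyregular functions it is decidable, and $\mathsf{TOWER}$-complete on for-programs.
\end{enumerate}
The third result implies that equivalence of polyregular functions is decidable, which answers a question of Boja\'nczyk. The first two rest on a representation of words by $6\times6$ matrices whose trace is a complete conjugacy invariant. This extends to free groups in dimension $12$ and disproves a conjecture of Lawton, Louder and McReynolds.
\end{abstract}

\section{Introduction}

Two words $u$ and $v$ are \emph{conjugate}, written $u\sim v$, if $u=xy$ and $v=yx$ for some words $x,y$. This is the monoid form of the relation in Dehn's conjugacy problem for groups. One can study it through a witness, that is, a word $z$ with $uz=zv$. One can also study it through invariants, such as the trace of a matrix product. This paper uses invariants.

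A relation is \emph{conjugate} if all its pairs are. Two functions $f,g$ from $\Sigma^*$ to $A^*$ are \emph{conjugate} if $f(w)\sim g(w)$ wherever both are defined. An input on which this fails is a \emph{counterexample}. We consider three classes.
\begin{itemize}
\item \emph{Rational relations} are given by finite automata whose transitions carry pairs of words (transducers), or by rational expressions over pairs of words.
\item \emph{Regular functions} are computed by deterministic two-way transducers.
\item \emph{Polyregular functions} are computed by pebble transducers or, equivalently, by the for-programs recalled below.
\end{itemize}

\begin{example}
The functions that map $a^n$ to $ab\,a^2b\cdots a^nb$ and to $ba\,ba^2\cdots ba^n$ are polyregular and conjugate. The first is not conjugate to $a^n\mapsto a^nb\cdots a^2b\,ab$, and the shortest counterexample is $a^3$.
\end{example}

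Aiswarya, Manuel and Sunny \cite{AMS} proved that conjugacy of a rational relation is decidable, in time exponential in the size of an expression for it. They asked for the precise complexity, and proposed the same problem for regular and polyregular functions. Our main result is the following.

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item Conjugacy of a rational relation is $\mathsf{NL}$-complete when the relation is given by a transducer, and $\mathsf{NC}^1$-complete when it is given by a rational expression.
\item Conjugacy of two deterministic two-way transducers is $\mathsf{PSPACE}$-complete.
\item Conjugacy of two polyregular functions is decidable. It is $\mathsf{TOWER}$-complete when they are given by for-programs.
\end{enumerate}
\end{theorem}

Here $\mathsf{NC}^1$ is the uniform class. The class $\mathsf{TOWER}$ consists of the problems solvable in time bounded by a tower of exponentials of elementary height, and completeness for it refers to elementary reductions \cite{Schmitz}.

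If $\#$ is a fresh letter, then $u\#\sim v\#$ holds exactly when $u=v$. Item 3 therefore has the following consequence.

\begin{corollary}\label{cor:equiv}
Equivalence of polyregular functions is decidable.
\end{corollary}

Items 1 and 2 come from linear algebra, once conjugacy has been expressed as an equality of traces (Theorem~\ref{thm:trace}). Item 3 needs further ideas, which we outline next.

\subsection{Conjugacy of Polyregular Functions}

A \emph{for-program} reads an input word and has finitely many Boolean variables, initially false. Its basic instructions output a letter or assign a Boolean variable. Instructions are combined by sequencing, conditionals and loops. A loop runs a position variable through all input positions, in increasing or decreasing order. A conditional tests a Boolean variable, the letter at a position variable, or the order of two position variables. For-programs, pebble transducers and MSO string-to-string interpretations define the same functions, and the translations are effective \cite{Boj,BKL}.

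\begin{definition}[Power Expression]
A \emph{power expression} is a letter, a product $EE'$ of two power expressions, or a power $E^n$ of one, with $n\ge1$. It denotes a nonempty word. Its \emph{size} is the number of nodes of its syntax tree, so the values of the exponents do not count.
\end{definition}

For instance, $((ab)^nc)^m$ has size $7$ for all $n$ and $m$. Let $\equiv_T$ be the congruence on words generated by the pairs $(u^T,u^{2T})$, where $u$ ranges over all words. We bound the length of a counterexample by means of two theorems.

\begin{theorem}[Small Expression Theorem]\label{thm:small}
From for-programs $f,g$ one can compute a number $C$ with the following property. If there is a nonempty counterexample, then some counterexample has a power expression of size at most $C$.
\end{theorem}

\begin{theorem}[Separation Theorem]\label{thm:sep}
There is an absolute constant $c$ such that the following holds for all $h\ge1$ and $L\ge2$. If $U\not\sim V$ have length at most $L$, then there is an integer $T$ with
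\[2\le T\le(ch^2)^hL^{1/h}\]
such that $U'\not\sim V'$ whenever $U'\equiv_TU$ and $V'\equiv_TV$.
\end{theorem}

A long word with an expression of size $C$ has an exponent that is at least a fixed root of its length. By the second theorem, the outputs on a counterexample are separated modulo $\equiv_T$, with $T$ below any prescribed root of that length. We show that for-programs respect these congruences up to a polynomial change of $T$. The large exponent can then be lowered without losing the counterexample.

\subsection{Related Work}

\paragraph{Conjugacy and Distances between Transducers:}
The algorithm of \cite{AMS} rewrites an expression as a sum of sumfree expressions and computes common witnesses. To our knowledge its exponential bound has not been improved. We do not use the witness theorems, and our algorithms do not produce witnesses. Conjugacy is used to compute edit distances between transducers \cite{AMS2}. Boundedness of the Hamming distance was recently shown to be $\mathsf{NL}$-complete \cite{DHJV}.

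\paragraph{Equivalence of Transducers:}
Equivalence is $\mathsf{PSPACE}$-complete for deterministic two-way transducers \cite{Gurari}. It is decidable for copyful streaming string transducers \cite{FR}, which cover some but not all polyregular functions. The polyregular case was posed in \cite{Boj} and is still listed as open in \cite{BFS,BLM}. A higher-order extension is undecidable \cite{BFS}. Section~\ref{sec:rational} uses Sch\"utzenberger's dimension argument \cite{Sch}, segment replacement in the style of test sets \cite{KPR}, and evaluation modulo a small prime \cite{LZ}.

\paragraph{Necklaces and Traces:}
Gr\"unbaum and Moore \cite{GM} proved that autocorrelations of order six determine a cyclic sequence; see also Pebody \cite{Pebody}. Every part of Theorem~\ref{thm:main} relies on their theorem. Traces in dimension two do not determine conjugacy \cite{Horowitz}. Lawton, Louder and McReynolds conjectured that no fixed dimension suffices for free groups \cite[Conjecture 1]{LLM}; see also \cite{Kapovich}.

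\paragraph{Others:}
Theorem~\ref{thm:small} uses Simon's factorisation forests \cite{Simon} and a counting form of the Sch\"utzenberger product \cite{Straubing}. Counting tuples of positions and taking iterated differences are familiar from $\Z$-polyregular functions \cite{CDL}. Theorem~\ref{thm:sep} concerns free Burnside monoids \cite{McCammond}, and its proof uses Krieger's marker construction \cite{Krieger}. Aperiodic windows and small moduli are standard in the separating words problem \cite{Robson,Chase}, and Bathie \cite{Bathie} applies them at two levels. That problem bounds the number of states of a separating automaton. We bound only the exponent $T$, and obtain nothing new about states.

\subsection{Organisation of the Paper}

Section~\ref{sec:tools} recalls the facts on words that we need. Section~\ref{sec:trace} proves the trace theorems, and Section~\ref{sec:rational} derives items 1 and 2 of Theorem~\ref{thm:main}. Theorems~\ref{thm:small} and \ref{thm:sep} are proved in Sections~\ref{sec:small} and \ref{sec:sep}. Section~\ref{sec:poly} combines them to prove item 3. Sections~\ref{sec:small}--\ref{sec:poly} can be read directly after Section~\ref{sec:tools}.

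\section{Combinatorial Tools on Words}\label{sec:tools}

\subsection{Periods}

A word has \emph{period} $p$ if any two of its letters at distance $p$ agree. By the theorem of Fine and Wilf, a word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.

\begin{proposition}\label{prop:period}
Let $X$ be a bi-infinite word or a word of length at least $2\ell$. Suppose that every factor of $X$ of length $2\ell$ has a period less than $\ell$. Then all these factors have the same least period, which is also the least period of $X$.
\end{proposition}

\begin{proof}
Two consecutive factors, with least periods $p$ and $q$, overlap in $2\ell-1\ge p+q$ letters. The overlap has period $\gcd(p,q)$ and contains a full period of each factor. Hence both factors have period $\gcd(p,q)$, and $p=q$. Any two letters of $X$ at distance $p$ lie in a common factor, so $X$ has period $p$. A smaller period of $X$ would be a period of the factors.
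\end{proof}

\subsection{Autocorrelations}

We identify letters with distinct positive integers, and index a word $u$ of length $n\ge1$ by $\Z_n$. Its \emph{autocorrelation} is the function
\[\cor_u(r_1,\dots,r_6)=\sum_{s\in\Z_n}u(s+r_1)\cdots u(s+r_6).\]
It is invariant under conjugacy. The converse is due to Gr\"unbaum and Moore, and we include a proof for completeness.

\begin{theorem}[\cite{GM}]\label{thm:GM}
If $|u|=|v|\ge1$ and $\cor_u=\cor_v$, then $u\sim v$.
\end{theorem}

\begin{proof}
Let $\zeta=e^{2\pi i/n}$ and $\hat u(\xi)=\sum_su(s)\zeta^{s\xi}$. If $\xi_1+\dots+\xi_6=0$ in $\Z_n$, then
\[\sum_{r_1,\dots,r_6}\cor_u(r_1,\dots,r_6)\,\zeta^{r_1\xi_1+\dots+r_6\xi_6}=n\prod_{i=1}^6\hat u(\xi_i).\]
Taking all $\xi_i=0$ gives $\hat u(0)=\hat v(0)>0$. Padding with zeros then gives $\prod\hat u(\xi_i)=\prod\hat v(\xi_i)$ for any list of at most six elements with sum zero. The list $\xi,-\xi$ shows that $\hat u$ and $\hat v$ have the same support $S=-S$. Put $\varphi=\hat v/\hat u$ on $S$, so that $\varphi(-\xi)=\varphi(\xi)^{-1}$. It follows that
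\[\psi(\xi_1+\dots+\xi_j)=\varphi(\xi_1)\cdots\varphi(\xi_j)\qquad(j\le3,\ \xi_i\in S)\]
is well defined on sums of at most three elements of $S$.

Let $\xi\in S$ have order $d$. The number $\hat u(\xi)$ is an integer polynomial in the primitive $d$-th root of unity $\zeta^\xi$. By Galois conjugation, $a\xi\in S$ for all $a$ coprime to $d$. Every even integer $m$ is a sum of two integers coprime to $d$: choose the first summand different from $0$ and $m$ modulo each prime divisor of $d$. So for every $m$, one of $m\xi$ and $(m+1)\xi$ is a sum of two elements of $S$, and the other is obtained from it by adding $\pm\xi$. Hence $\psi$ is defined at both, and $\psi((m+1)\xi)=\psi(m\xi)\varphi(\xi)$. Thus $\psi$ restricts to a character of the subgroup generated by $\xi$, say $\eta\mapsto\zeta^{k_\xi\eta}$.

If $\xi,\xi'\in S$ have orders $d,d'$, their subgroups share an element of order $\gcd(d,d')$. Therefore $k_\xi\equiv k_{\xi'}$ modulo $\gcd(d,d')$. The Chinese remainder theorem gives one integer $k$ that is congruent to each $k_\xi$ modulo the order of $\xi$. Then $\hat v(\xi)=\zeta^{k\xi}\hat u(\xi)$ for all $\xi$, which means that $v(s)=u(s-k)$.
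\end{proof}

\section{Trace Theorems}\label{sec:trace}

\subsection{Trace Theorem for Free Monoids}

Let $t,x_1,\dots,x_6$ be indeterminates, and let $e_{ij}$ be the $6\times6$ matrix units. Define a morphism $\mu$ on $A^*$ by
\[\mu(a)=(I+at\,e_{12})(I+at\,e_{23})\cdots(I+at\,e_{56})(I+at\,e_{61})\operatorname{diag}(x_1,\dots,x_6).\]
Each $\mu(a)$ has determinant $x_1\cdots x_6$, so it is invertible over $K=\mathbb Q(t,x_1,\dots,x_6)$.

\begin{theorem}[Trace Theorem]\label{thm:trace}
Words $u,v$ are conjugate if and only if $\tr\mu(u)=\tr\mu(v)$.
\end{theorem}

\begin{proof}
Conjugate words have equal traces. Conversely, suppose that the traces are equal. At $t=0$ the trace of $\mu(u)$ is $\sum_ix_i^{|u|}$. So $|u|=|v|=n$, and we may assume $n\ge1$.

Expand $\tr\mu(u)$ as a sum over closed walks on the indices $1,\dots,6$. A walk that contributes to the coefficient of $t^6$ makes each of the steps $1\to2,\dots,6\to1$ exactly once. Let $s_i\in\Z_n$ be the position of the letter in which it leaves index $i$, and put $s_0=s_6$. Let $g_i$ be the number of diagonal factors that it passes at index $i$. Then $s_i=s_{i-1}+g_i$ and $\sum g_i=n$. Also $g_1\ge1$, because the step $6\to1$ is the last one available within a letter.

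Conversely, any $s_0\in\Z_n$ and any nonnegative $g_1,\dots,g_6$ with $g_1\ge1$ and $\sum g_i=n$ determine exactly one such walk. Hence the coefficient of $t^6x_1^{g_1}\cdots x_6^{g_6}$ is
\[\cor_u(g_1,\ g_1+g_2,\ \dots,\ g_1+\dots+g_6).\]
Up to a common translation and a permutation, every argument of $\cor_u$ has this form. So $\cor_u=\cor_v$, and Theorem~\ref{thm:GM} applies.
\end{proof}

Small primes suffice to detect a difference of traces.

\begin{corollary}\label{cor:prime}
Let $L\ge2$, and let $u\not\sim v$ have length at most $L$ and letters in $\{1,\dots,L\}$. Then $\tr\mu(u)$ and $\tr\mu(v)$ differ at some point of $\F_p^7$, for some prime $p\le L^{O(1)}$.
\end{corollary}

\begin{proof}
Their difference is a nonzero integer polynomial of degree at most $6L$ in each variable. Its coefficients have absolute value $2^{O(L\log L)}$, so a fixed nonzero coefficient has $O(L\log L)$ prime divisors. Some prime $p$ with $6L<p\le L^{O(1)}$ does not divide it. A nonzero polynomial over $\F_p$ of degree less than $p$ in each variable does not vanish everywhere.
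\end{proof}

\subsection{Trace Theorem for Free Groups}

The next result is not needed later. It disproves Conjecture 1 of \cite{LLM}.

\begin{theorem}\label{thm:group}
Every finitely generated free group has a representation in $\mathrm{SL}_{12}(\mathbb C)$ under which non-conjugate elements have different traces.
\end{theorem}

\begin{proof}
Let $B$ consist of the generators and their inverses, write $\bar b$ for the inverse of $b$, and define $\mu$ on $B^*$ as above. Choose pairwise distinct lines $\ell_b\subset\mathbb Q^2$ for $b\in B$. Let $P_b$ be the projection onto $\ell_b$ along $\ell_{\bar b}$. With a new indeterminate $z$, put
\[\rho(b)=z\,P_b\otimes\mu(b)+z^{-1}P_{\bar b}\otimes\mu(\bar b)^{-1}.\]
Since $P_b$ and $P_{\bar b}$ are complementary projections, $\rho(b)\rho(\bar b)=I$ and $\det\rho(b)=\det\mu(b)/\det\mu(\bar b)=1$. So $\rho$ is a representation in $\mathrm{SL}_{12}$.

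Let $w=b_1\cdots b_n$ be cyclically reduced, with $n\ge1$. The coefficient of $z^n$ in $\tr\rho(w)$ is $c_w\tr\mu(w)$, where $c_w=\tr(P_{b_1}\cdots P_{b_n})$. The projections have rank one, and $P_b$ kills $\ell_{b'}$ only for $b'=\bar b$. Hence $c_w$ is a nonzero rational number, and $\tr\rho(w)$ has degree $n$ in $z$.

The trace therefore determines $n$ and $c_w\tr\mu(w)$. Setting $t=0$ recovers $c_w$. So the trace determines $\tr\mu(w)$, and with it $w$ up to a cyclic shift. Finally, substitute algebraically independent complex numbers for the indeterminates.
\end{proof}

It is shown in \cite{LLM} that a group with such a representation has polynomial conjugacy separability growth. Thus non-conjugate elements of length at most $n$ in a fixed free group remain non-conjugate in a finite quotient of order $n^{O(1)}$.

\section{Deciding Conjugacy of Rational Relations and Regular Functions}\label{sec:rational}

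\subsection{Transducers}

Call an accepting path of a transducer \emph{bad} if its label is not a conjugate pair.

\begin{lemma}[Replacement Lemma]\label{lem:replace}
Suppose that a bad path contains consecutive segments $\alpha_1,\dots,\alpha_{72}$. Let $\beta_i$ be a path with the same endpoints as $\alpha_i$. Then some path obtained by replacing one or more of the $\alpha_i$ by the corresponding $\beta_i$ is bad.
\end{lemma}

\begin{proof}
Give a path with label $(u,v)$ the value $(\mu(u),\mu(v))$. This is an invertible element of the $72$-dimensional algebra $M_6(K)\times M_6(K)$. By Theorem~\ref{thm:trace}, an accepting path is bad exactly when the linear form $(X,Y)\mapsto\tr X-\tr Y$ is nonzero at its value.

Write paths for their values. The $73$ elements $Q_j=\alpha_1\cdots\alpha_j\beta_{j+1}\cdots\beta_{72}$ are linearly dependent, so $Q_j=\sum_{i<j}c_iQ_i$ for some $j$. Multiplying on the right by $(\beta_{j+1}\cdots\beta_{72})^{-1}\alpha_{j+1}\cdots\alpha_{72}$ gives
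\[\alpha_1\cdots\alpha_{72}=\sum_{i<j}c_i\,\alpha_1\cdots\alpha_i\,\beta_{i+1}\cdots\beta_j\,\alpha_{j+1}\cdots\alpha_{72}.\]
Restore the rest of the path on both sides and apply the linear form. Some term on the right is nonzero.
\end{proof}

\begin{proposition}\label{prop:NL}
A transducer with $m$ states that has a bad path has one with fewer than $72m$ transitions. Conjugacy of transducers is $\mathsf{NL}$-complete.
\end{proposition}

\begin{proof}
A bad path with at least $72m$ transitions has $72$ consecutive segments of length $m$. Each contains a loop. Removing these loops gives paths $\beta_i$, and Lemma~\ref{lem:replace} gives a shorter bad path.

To detect a bad path, guess a prime $p$ of polynomial size and a point of $\F_p^7$. Then guess an accepting path one transition at a time, storing only the two matrices evaluated at that point. Accept if their traces differ. This takes logarithmic space, and it is correct by Corollary~\ref{cor:prime}. As $\mathsf{NL}$ is closed under complement, the upper bound follows.

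For hardness, label the edges of a directed graph by $(\varepsilon,\varepsilon)$ and make the source initial. Add a transition labelled $(a,b)$ from the target to a new final state. The relation is conjugate exactly when the target is unreachable.
\end{proof}

\subsection{Rational Expressions}

Expressions are fully parenthesised and may contain $\emptyset$. We use the theorem that evaluation of Boolean formulas, and of monotone ones, is $\mathsf{NC}^1$-complete \cite{Buss}.

\begin{proposition}
Conjugacy of rational expressions is $\mathsf{NC}^1$-complete.
\end{proposition}

\begin{proof}
For hardness, take a monotone formula and replace true, false, $\vee$, $\wedge$ by $(a,b)$, $\emptyset$, sum and product. The resulting relation contains only non-conjugate pairs. It is empty exactly when the formula is false.

For the upper bound, emptiness of each subexpression is an instance of formula evaluation. So we may remove empty subexpressions, turning $\emptyset^*$ into $(\varepsilon,\varepsilon)$. Build the usual transducer with states $\inn_F,\out_F$ for each subexpression $F$. A leaf $F$ has a transition $\inn_F\to\out_F$ labelled by its pair. The other transitions are labelled $(\varepsilon,\varepsilon)$:
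\begin{itemize}
\item for $F=G+H$, from $\inn_F$ to $\inn_G$ and $\inn_H$, and from $\out_G$ and $\out_H$ to $\out_F$;
\item for $F=GH$, the transitions $\inn_F\to\inn_G$, $\out_G\to\inn_H$ and $\out_H\to\out_F$;
\item for $F=G^*$, the transitions $\inn_F\to\inn_G$, $\out_G\to\out_F$, $\inn_F\to\out_F$ and $\out_G\to\inn_G$.
\end{itemize}
The \emph{crossing} of $F$ is the path from $\inn_F$ to $\out_F$ that skips every star and takes the left summand of every sum. For a subexpression $G$ of $F$, the \emph{descent} from $\inn_F$ to $\inn_G$ follows the syntax tree and crosses left factors where necessary. The \emph{ascent} from $\out_G$ to $\out_F$ is symmetric. These paths and the single transitions are called \emph{basic}.

If there is a path from $p$ to $q$, then there is one made of at most five basic paths. To see this, take the smallest $F$ whose transducer contains the given path. That transducer has no transition into $\inn_F$ and none out of $\out_F$.
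\begin{itemize}
\item If the path visits $\inn_F$, then $p=\inn_F$. A descent and possibly a crossing reach $q$.
\item The case where it visits $\out_F$ is symmetric.
\item Otherwise it uses a transition $\out_G\to\inn_H$, where $G,H$ are children of $F$ (possibly equal), $p$ lies in $G$ and $q$ lies in $H$. A crossing, an ascent, this transition, a descent and a crossing suffice.
\end{itemize}

Suppose that a bad path is made of at least $6\cdot72$ basic paths. Group them in sixes and apply Lemma~\ref{lem:replace}. This gives a bad path made of fewer. So it is enough to test the polynomially many accepting paths made of fewer than $432$ basic paths.

The label of a basic path is the product, in textual order, of a set of leaves. This set is first-order definable from the syntax tree and the endpoints. Parsing, concatenation and comparing all cyclic shifts of two explicit words are in $\mathsf{TC}^0$. Hence all the tests can be made in parallel in $\mathsf{NC}^1$.
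\end{proof}

\subsection{Two-Way Transducers}

\begin{proposition}
Conjugacy of deterministic two-way transducers is $\mathsf{PSPACE}$-complete.
\end{proposition}

\begin{proof}
Let each transducer have at most $m$ states and accept by moving off the right end marker. An accepting run crosses a boundary between cells at most $m$ times in each direction. Its part to the left of the boundary therefore consists of at most $m$ \emph{pieces}.

Form the standard one-way automaton that guesses the crossing sequences of both runs. It has $N=2^{O(m\log m)}$ states, and its transitions can be checked in polynomial space. Along a transition, the new pieces are assembled from the old pieces and from steps on the current cell. Each old piece is used exactly once.

For each transducer, take the tensor product of the $\mu$-images of the outputs of its pieces. The pair of tensors lies in a space of dimension at most $d=2\cdot36^m$. By multilinearity, each transition acts linearly on it. At the end, the difference of the traces is a linear form in it.

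Consider a shortest accepting path on which this form is nonzero. If a state occurred more than $d$ times, the vector at one visit would be a linear combination of those at earlier visits. Cutting out one of the loops would then give a shorter such path. So the path has length less than $Nd$, and the outputs have at most exponential length.

The prime in Corollary~\ref{cor:prime} thus has polynomially many bits. We guess the prime, the point and the path, storing one matrix modulo $p$ for each piece. Savitch's theorem gives the upper bound.

For hardness, intersection emptiness of deterministic automata is $\mathsf{PSPACE}$-complete \cite{Kozen}. Let $f$ run the automata one after another, and output $a$ if all accept and $\varepsilon$ otherwise. Let $g$ always output $\varepsilon$.
\end{proof}

\section{Existence of Counterexamples with Small Expressions}\label{sec:small}

This section proves Theorem~\ref{thm:small}. Fix for-programs $f,g$ whose loops are nested to depth at most $k$, where $k\ge1$.

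\subsection{Counting Output Positions}

An output position is an executed pair $(\iota,\bar t)$. Here $\iota$ is an output instruction, and $\bar t$ lists the values of the at most $k$ enclosing loop variables. The letter is determined by $\iota$. The order of two output positions is determined by their instructions and by the order of the input positions involved.

The statement that $(\iota,\bar t)$ is executed is an MSO formula in $\bar t$, of size elementary in the program. Indeed, by induction on a subprogram, one can say that it turns one Boolean valuation into another, or reaches $\iota$ from a given valuation. For a loop, set variables guess the valuation before each iteration.

The translation from MSO to automata now gives a morphism $\lambda\colon\Sigma^*\to M$ to a finite monoid, common to $f$ and $g$, with the following property. Whether $(\iota,\bar t)$ is executed depends only on $\iota$, the order type of $\bar t$, the letters at $\bar t$, and the $\lambda$-images of the factors into which $\bar t$ cuts the input.

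A \emph{type} of \emph{level} $j\le k$ is a sequence $\tau=(m_0,a_1,m_1,\dots,a_j,m_j)$ with $m_i\in M$ and $a_i\in\Sigma$. Let $\#_\tau(w)$ be the number of factorisations $w=w_0a_1w_1\cdots a_jw_j$ with $\lambda(w_i)=m_i$ for all $i$. Let $d$ be the number of types.

Consider the automaton whose states are the types. On a letter $a$ it can multiply the last component by $\lambda(a)$. Below level $k$ it can instead append $a,1$. For a prime $p$, let $\eta_p(w)\in M_d(\F_p)$ count its paths labelled $w$, modulo $p$. Then $\eta_p$ is a morphism with two properties.
\begin{enumerate}
\item[(P1)] The matrix $\eta_p(w)$ determines $\lambda(w)$ and all the numbers $\#_\tau(w)\bmod p$. They are read off the row of the type $(1)$.
\item[(P2)] With the types ordered by level, $\eta_p(w)$ is block upper triangular. Its $k+1$ diagonal blocks depend only on $\lambda(w)$.
\end{enumerate}

For a word $U$ and positions $s_1,\dots,s_6$ of $U$, record the six letters and the cyclic distances from $s_1$ to each $s_i$. The distances are taken in $\{0,\dots,|U|-1\}$ and then reduced modulo $p$. Let $I_p(U)$ be the integer vector that counts how many of the $|U|^6$ tuples give each record. It is invariant under conjugacy.

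If $p>|U|,|V|$ and $I_p(U)=I_p(V)$, then $U$ and $V$ have the same length and the same autocorrelation. So $U\sim V$ by Theorem~\ref{thm:GM}. Put
\[\Delta_p(w)=I_p(f(w))-I_p(g(w)).\]
Thus $w$ is a counterexample if and only if $\Delta_p(w)\ne0$ for some prime $p$.

\begin{lemma}[Cancellation Lemma]\label{lem:cancel}
Let $r=6k+1$, and suppose that $\eta_p(x_{i,0})=\eta_p(x_{i,1})$ for $1\le i\le r$. Then for every word $y$,
\[\sum_{b\in\{0,1\}^r}(-1)^{b_1+\dots+b_r}\,\Delta_p(x_{1,b_1}\cdots x_{r,b_r}\,y)=0.\]
\end{lemma}

\begin{proof}
Expand the sum into signed records. Each is indexed by $b$, one of the two programs, and six output positions. These involve at most $6k$ input positions, so some factor $x_{i,b_i}$ contains none of them. Take the least such $i$ and flip $b_i$. We show that the six output positions survive and keep their record. The flip is then a sign-reversing involution, which proves the lemma.

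By (P1) the factor keeps its $\lambda$-image. So the six pairs are still executed, with the same letters and in the same order.

A cyclic distance counts the executed pairs $(\iota,\bar t)$ in a cyclic interval bounded by two of the six. Classify all pairs $(\iota,\bar t)$ by the following data:
\begin{itemize}
\item the instruction $\iota$ and the values of the components outside the factor;
\item the order type of the components inside the factor;
\item the type $\tau$ of the factorisation that those components induce on it.
\end{itemize}
The class determines whether the pair is executed and whether it lies in the interval. It has $\#_\tau(x_{i,b_i})$ members. By (P1) this number is unchanged modulo $p$.
\end{proof}

\subsection{Small Representatives}

The bound in the next lemma does not depend on $p$.

\begin{lemma}\label{lem:gen}
There is a computable number $C_0=2^{O(d^2|M|)}$ with the following property. For every prime $p$ and every nonempty word $w$, some word $w'$ with $\eta_p(w')=\eta_p(w)$ has a power expression of size at most $C_0$.
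\end{lemma}

\begin{proof}
Say that a matrix has \emph{cost} at most $s$ if it is the $\eta_p$-image of a word with an expression of size at most $s$. By Simon's theorem \cite{Simon}, $w$ has a factorisation tree of height at most $9|M|$. Its leaves are letters. Each internal node has either two children, or any number of children with one and the same idempotent $\lambda$-image.

It suffices to show that a node whose children cost at most $s$ costs at most $2^{O(d^2)}s$. This is clear for binary nodes and for nodes with at most $k$ children, since $k<d$.

For any other node, let $S$ be the semigroup generated by the matrices of its children. By (P2), all elements of $S$ have the same diagonal blocks $D_0,\dots,D_k$, and these are idempotent. So all elements of $S$ have rank at least $r=\sum_j\rk D_j$.

\emph{A product of $k+1$ or more elements of $S$ has rank $r$.} We bound the rank of a product of $k+1$ elements by induction on the number of blocks. The case of one block is clear. Let $V$ be the invariant space of column vectors supported on the first $k$ blocks. Write the product as $zy$ with $y\in S$. The image of $y$ modulo $V$ has dimension $\rk D_k$. Hence $\rk(zy)\le\dim zV+\rk D_k$. By induction, $\dim zV\le\sum_{j<k}\rk D_j$.

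\emph{Reduction to a group.} Group the children into consecutive products $x_1,\dots,x_m$, each of between $k+1$ and $2k+1$ matrices. Choose $\omega\ge2$ such that all $\omega$-th powers in $S$ are idempotent, and put $e=x_1^\omega$.

The idempotent $(ex_i)^\omega$ has rank at least $r=\rk x_i$, and its kernel contains that of $x_i$. The two kernels are therefore equal, and so $x_i(ex_i)^\omega=x_i$. With $x_i'=x_i(ex_i)^{\omega-1}$ this reads $x_i=x_i'ex_i$. Consequently
\[x_1\cdots x_m=x_1'\,g_1\cdots g_{m-1}\,e\,x_m,\qquad\text{where }g_i=e\,x_ix_{i+1}'\,e.\]
Each of $e$, $x_i$, $x_i'$ and $g_i$ costs $O(ks)$.

For $z\in eSe$, the matrix $z-e$ is strictly block upper triangular, and $z$ commutes with $e$. Thus $z^{p^j}-e=(z-e)^{p^j}=0$ for large $j$. So the $g_i$ generate a $p$-group $G$ with identity $e$. Its order is at most $p^{d^2}$.

\emph{Products in the group.} The lower central series of $G$ has length at most $d^2$. Its $j$-th factor is abelian and is generated by the left-normed commutators of weight $j$ in the $g_i$. If this factor has order $p^{c_j}$, then at most $c_j$ of those commutators generate it. Since $\sum c_j\le d^2$, every element of $G$ is a product of at most $d^2$ powers of commutators of weight at most $d^2$.

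Inverses in $G$ are positive powers. Hence every element of $G$ costs $2^{O(d^2)}s$, and so does $x_1\cdots x_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Choose $p$ so that $\Delta_p$ is nonzero on some nonempty word. Let $\mathcal B$ be the set of words with an expression of size at most $C_0$. It contains the letters. Take $w=w_1\cdots w_m$ with $w_i\in\mathcal B$, $\Delta_p(w)\ne0$ and $m\ge1$ minimal.

Suppose that $m\ge12k+2$. For $i\le6k+1$, put $x_{i,0}=w_{2i-1}w_{2i}$. By Lemma~\ref{lem:gen}, choose $x_{i,1}\in\mathcal B$ with the same $\eta_p$-image. Lemma~\ref{lem:cancel} expresses $\Delta_p(w)$ through values of $\Delta_p$ on products of fewer words of $\mathcal B$. These values vanish, a contradiction.

Hence $m\le12k+1$, and we can take $C=(12k+1)(C_0+1)$.
\end{proof}

\section{Separation of Non-Conjugate Words}\label{sec:sep}

This section proves Theorem~\ref{thm:sep}. We need to keep the threshold and the period of a power apart. Let $\approx_{T,Q}$ be the least equivalence relation on words that contains conjugacy and all pairs $(u^Ty,u^{T+Q}y)$.

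The next lemma shortens words by a factor $\ell$, while adding only $O(\ell)$ to the threshold.

\begin{lemma}[Compression Lemma]\label{lem:compress}
Let $\ell,L\ge2$, and let $U\not\sim V$ have length at most $L$. There are a positive integer $q=O(\log L)$ and a map $\Theta$ from words to words over another finite alphabet such that:
\begin{enumerate}
\item[(a)] $|\Theta(X)|\le\max(1,|X|/\ell)$ for all $X$;
\item[(b)] $\Theta(U)\not\sim\Theta(V)$;
\item[(c)] if $q$ divides $Q$ and $X\approx_{T+13\ell,Q}Y$, then $\Theta(X)\approx_{T,Q}\Theta(Y)$.
\end{enumerate}
The constant in the bound on $q$ is absolute.
\end{lemma}

\subsection{Marks and Blocks}

For a nonempty word $X$, let $X^\Z$ be its bi-infinite repetition. The \emph{window} at a position is the factor of length $2\ell$ starting there. The position is \emph{periodic} if its window has a period less than $\ell$.

Fix a linear order on the words of length $2\ell$, and process them in increasing order. When a word is processed, \emph{mark} every non-periodic position with that window, unless a position at distance less than $\ell$ was marked at an earlier stage. This is Krieger's construction \cite{Krieger}.

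Two distinct positions at distance less than $\ell$ with equal windows are periodic. So marks are at least $\ell$ apart. A position at distance at least $\ell$ from all marks is periodic. The marking commutes with shifts, and hence repeats with period $|X|$.

If there are marks, they cut a conjugate of $X$ into \emph{blocks} of length at least $\ell$. If there are none, we regard $X$ as a single block. Each block $B$ receives a \emph{head} and a number $p(B)$, as follows.
\begin{itemize}
\item If $B$ lies between marks and $|B|<3\ell$, its head is $B$ and $p(B)=1$.
\item If $B$ lies between marks and $|B|\ge3\ell$, its head is its prefix of length $3\ell$. Remove the first $\ell$ letters of $B$. Every window inside the remainder starts at a periodic position. By Proposition~\ref{prop:period}, these windows and the remainder have a common least period $p(B)<\ell$.
\item If there are no marks, then $X^\Z$ has least period $p(B)<\ell$, again by Proposition~\ref{prop:period}. The head is a special symbol naming the conjugacy class of the primitive root of $X$.
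\end{itemize}
The head determines $p(B)$. The head and the length together determine $B$, up to conjugacy in the third case.

Given $q$, the \emph{code} of $B$ is the pair
\[\bigl(\text{head of }B,\ \ |B|\bmod q\,p(B)\bigr).\]
There are finitely many codes. Let $\Theta(X)$ list the codes of the blocks, starting from any one of them, and let $\Theta(\varepsilon)=\varepsilon$. Then $\Theta$ maps conjugate words to conjugate words, and (a) holds.

\subsection{Proof of the Compression Lemma}

\begin{proof}[Proof of (b)]
The blocks do not depend on $q$. If $U$ and $V$ have different numbers of blocks, take $q=1$.

Otherwise, number the heads occurring in $U$ and $V$ by integers in $\{0,\dots,2L-1\}$. Give a block with head number $j$ the value $|B|+jL$, which lies in $\{1,\dots,2L^2\}$. The value determines the block, so the two sequences of values are not conjugate. By Theorem~\ref{thm:GM}, their autocorrelations differ at some argument. The difference has absolute value at most $L(2L^2)^6$.

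By Chebyshev's estimate, $\operatorname{lcm}(1,\dots,x)$ grows exponentially in $x$. So some $q=O(\log L)$ does not divide this difference. The code of a block determines its value modulo $q$. If $\Theta(U)$ and $\Theta(V)$ were conjugate, the two autocorrelations would agree modulo $q$, which they do not.
\end{proof}

\begin{proof}[Proof of (c)]
Let $u$ be nonempty and put $X_e=u^ey$. It suffices to show that $\Theta(X_e)\approx_{T,Q}\Theta(X_{e+Q})$ for $e=T+13\ell$.

We first show that marking is local in the presence of powers of $u$. A \emph{chain} is a sequence of positions with strictly decreasing windows, in which consecutive positions are at distance less than $\ell$. Whether $i$ is marked depends only on the windows at distance less than $\ell$ from the chains that start at $i$.

A chain cannot pass through a stretch of $2\ell|u|$ positions whose windows lie inside a power of $u$. It would visit at least $2|u|$ of those positions, and they have at most $|u|$ distinct windows. Consequently, if an occurrence of $u^{5\ell}$ lies on each side of $i$, then whether $i$ is marked depends only on the factor reaching from the first occurrence through the second.

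Put $z=u^{5\ell}yu^{5\ell}$. For $e\ge10\ell$, the word $X_e$ is conjugate to $u^{e-10\ell}z$. In $X_e^\Z$, each displayed copy of $u$ or $z$ is immediately preceded and followed by $u^{5\ell}$. The marked cyclic word is therefore
\[\bar u^{\,e-10\ell}\,\bar z,\]
where the markings $\bar u$ and $\bar z$ do not depend on $e$. Moreover, $\bar u^{\Z}$ is the marking of $u^\Z$.

\paragraph{Case 1: When $\bar u$ contains a mark.}
Write $\bar u=\alpha\beta$, where $\beta$ begins with a mark. The marked cyclic word is $(\beta\alpha)^{e-10\ell-1}\beta\bar z\alpha$. Both $\beta\alpha$ and $\beta\bar z\alpha$ are products of whole blocks. Hence $\Theta(X_e)\sim\gamma^{e-10\ell-1}\delta$, with $\gamma$ and $\delta$ independent of $e$. The exponent is at least $T$, so the claim follows.

\paragraph{Case 2: When $\bar u$ contains no mark.}
Then $u^\Z$ has least period $p<\ell$, and $p$ divides $|u|$. The words $X_e$ and $X_{e+Q}$ have the same blocks, except that the block $B$ containing $u^{e-10\ell}$ gains $Q|u|$ letters.

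Suppose that $\bar z$ contains a mark. Since $e-10\ell\ge3\ell$, the block $B$ keeps its prefix of length $3\ell$. It also contains a window of $u^\Z$ beyond its first $\ell$ letters, so $p(B)=p$.

Suppose that $\bar z$ contains no mark. Then $X_e^\Z$ and $X_{e+Q}^\Z$ have no marks and share a window with $u^\Z$. By Proposition~\ref{prop:period}, both are shifts of $u^\Z$. Again the head is unchanged and $p(B)=p$.

In both situations $Q|u|$ is a multiple of $qp$. The code is unchanged, and $\Theta(X_e)\sim\Theta(X_{e+Q})$.
\end{proof}

\subsection{Proof of the Separation Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Take $\ell=\lceil L^{1/h}\rceil$. Apply Lemma~\ref{lem:compress} $h$ times, each time to the pair produced by the previous application. Let $Q$ be the product of the $h$ resulting numbers $q$.

By (a) and (b), we end with two non-conjugate words of length at most one. Each such word is alone in its $\approx_{2,Q}$-class. By (c), $U\not\approx_{2+13h\ell,Q}V$.

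Let $T$ be the least multiple of $Q$ with $T\ge2+13h\ell$. The relation $\approx_{2+13h\ell,Q}$ contains both $\equiv_T$ and $\sim$. So $U\equiv_TU'\sim V'\equiv_TV$ is impossible.

Finally, $T\le2+13h\ell+Q$ and $Q\le(c_0\log_2L)^h$ for an absolute constant $c_0$. Since $\log_2L\le h^2L^{1/h^2}$, we have $Q\le(c_0h^2)^hL^{1/h}$. The stated bound follows.
\end{proof}

\section{Deciding Conjugacy of Polyregular Functions}\label{sec:poly}

Let $f,g$ be for-programs of total size $N\ge2$ and loop depth at most $k$, where $k\ge1$. Let $\kappa$ be the factorial of the number of valuations of their Boolean variables.

\begin{lemma}[Pumping Lemma]\label{lem:pump}
Let $T\ge2$ and $T'=(3\kappa T)^k$. If $w\equiv_{T'}w'$, then $f(w)\equiv_Tf(w')$ and $g(w)\equiv_Tg(w')$.
\end{lemma}

\begin{proof}
An input for a subprogram is a word in which the values of the enclosing loop variables are flagged. The \emph{effect} of the subprogram on that input maps each initial valuation to the final valuation and the $\equiv_T$-class of the output. Effects compose associatively.

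Put $T_j=(3\kappa T)^j$. We prove the following by structural induction: if a subprogram has loop depth at most $j$ and $u$ has no flags, then its effect is the same on $xu^{T_j}y$ and on $xu^{2T_j}y$. It follows that any exponent of $u$ that is at least $T_j$ can be increased by a multiple of $T_j$. The lemma is the case of the whole program.

Basic instructions and tests do not see the exponent. Sequencing and conditionals preserve the claim. It remains to treat a loop whose body has depth at most $j$. Put $S=T_j$, and run the loop on $xu^{mS}y$ with $m\ge2$.

The iterations at positions of $x$ and $y$ have effects independent of $m$. Consider an iteration inside a copy of $u$, with $i$ copies to its left and $i'$ to its right. By induction, its effect is unchanged when $i\ge S$ or $i'\ge S$ is increased by $S$.

Divide the copies into $m$ groups of $S$. The effects of the first and last groups are then independent of $m$. The other groups all have one effect $\sigma$, also independent of $m$. So the loop has effect $\alpha\sigma^{m-2}\beta$, with $\alpha$ and $\beta$ independent of $m$.

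From any valuation, $\sigma^\kappa$ reaches a valuation that $\sigma^\kappa$ fixes. Further applications of $\sigma^\kappa$ repeat the same output. Therefore $\sigma^n=\sigma^{n+\kappa T}$ for all $n\ge\kappa(T+1)$. As $3\kappa T-2\ge\kappa(T+1)$, the loop has the same effect for $m=3\kappa T$ and for $m=6\kappa T$. This is the claim for $T_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 3]
Let $C$ be given by Theorem~\ref{thm:small}, and suppose that there is a nonempty counterexample. Among the counterexamples with an expression of size at most $C$, let $w$ be a shortest one. Put $n=|w|$.

Both outputs have length at most $L=Nn^k$. Apply Theorem~\ref{thm:sep} to $f(w)$ and $g(w)$ with $h=2k^2C$. Let $T$ be the resulting integer, and put $T'=(3\kappa T)^k$.

Suppose that an exponent in the expression for $w$ is at least $2T'$. Lower it by $T'$. This gives a shorter word $w'\equiv_{T'}w$ with an expression of the same size. By Lemma~\ref{lem:pump}, $f(w')\equiv_Tf(w)$ and $g(w')\equiv_Tg(w)$. By the choice of $T$, the word $w'$ is a counterexample. This contradicts the choice of $w$.

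All exponents are thus less than $2T'$. With $H=C\,2^C\bigl(3\kappa(ch^2)^h\bigr)^{kC}$, we obtain
\[n\le C(2T')^C\le H\,L^{kC/h}=H\,(Nn^k)^{1/(2k)}\le HN\sqrt n.\]
So $n\le(HN)^2$, and the following algorithm decides conjugacy.
\begin{enumerate}
\item Compute $M$, $C$ and $H$.
\item Run both programs on every word of length at most $(HN)^2$, including the empty word.
\item Answer yes if and only if all the resulting pairs are conjugate.
\end{enumerate}

The monoid $M$ comes from MSO formulas of elementary size. It is therefore computable in time bounded by a tower of elementary height. The remaining work is elementary in $|M|$ and $N$, so the problem is in $\mathsf{TOWER}$. Decidability for pebble transducers and MSO interpretations follows from the translations in \cite{Boj,BKL}.

For hardness, satisfiability of first-order sentences on finite words is $\mathsf{TOWER}$-hard \cite{Stockmeyer,Schmitz}. A for-program evaluates such a sentence with one loop for each quantifier. Let $f$ output $a$ if the sentence holds and $\varepsilon$ otherwise, and let $g$ always output $\varepsilon$. They are conjugate exactly when the sentence is unsatisfiable.
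\end{proof}

The programs in the last reduction are conjugate exactly when they are equivalent. Hence equivalence of for-programs is $\mathsf{TOWER}$-complete as well.

\section{Conclusion}

Conjugacy is decidable for rational relations, regular functions and polyregular functions. In each case we have matching upper and lower complexity bounds for a standard presentation. Decidability of polyregular equivalence is a special case.

Some quantitative questions remain. For pebble transducers and MSO interpretations we proved decidability, but did not analyse the cost of translating them into for-programs. The complexity of conjugacy and equivalence for a fixed number of pebbles is open. We also do not know the least dimension in which traces determine conjugacy. By \cite{Horowitz} and Section~\ref{sec:trace}, it lies between $3$ and $6$ for words, and between $3$ and $12$ for free groups.

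\end{document}
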